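\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\SL}{{\rm SL}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title[Expander representations of Kazhdan lattices]{Expander representations of Kazhdan lattices over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that the finite-dimensional irreducible representations of $\SL_n(\mathbb{Z})$, $n\geq 3$, over all fields form a uniform family of dimension expanders, and thus of expander representations of a generalized Kronecker quiver. More generally, for a lattice in a simple real Lie group with property (T), every almost invariant subspace of a representation over any field is close to an invariant one. The proof uses harmonic maps to the building of filtrations of a vector space.
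\end{abstract}
\maketitle
\parindent0pt

\section{Introduction}

A dimension expander is a tuple of linear operators which enlarges every subspace of at most half the ambient dimension by a definite factor. Wigderson suggested that the irreducible representations of a finite group, evaluated at the generators of an expanding Cayley graph, should always have this property. Lubotzky and Zelmanov \cite{LZ} confirmed this over the complex numbers. They showed that the finite-dimensional irreducible unitary representations of a group with Kazhdan's property (T) expand uniformly, by treating the orthogonal projection to a subspace as an almost invariant vector. They also showed that the suggestion can fail over finite fields, where this argument is not available.\\[1ex]
Dimension expanders in positive characteristic have since been obtained by other means: from monotone expanders \cite{DS,BY}, from algebraic codes \cite{FG,GRX}, as general representations of generalized Kronecker quivers \cite{R1}, and by random choice \cite{JR}. In \cite{R2}, expansion is formulated as a quantitative form of slope stability, and uniform expanders are shown to exist for all wild quivers. These methods produce expanders, but do not decide whether the representations of a given group expand. To our knowledge, uniform expansion of all irreducible representations in characteristic $p$ was not known for any finitely generated group having such representations of unbounded finite dimension.\\[1ex]
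We establish it for $\SL_n(\mathbb{Z})$, $n\geq 3$, and for all other lattices in simple real Lie groups with property (T), with one constant for all fields. In particular, Wigderson's suggestion holds in every characteristic for the groups $\SL_n(\mathbb{Z}/m\mathbb{Z})$, $n\geq 3$ fixed, with their elementary generators. This follows from our main result, Theorem \ref{main}, which is an analogue of property (T) for subspaces: in any representation of such a lattice, a subspace which the generators move by at most $r$ dimensions differs from a subrepresentation by at most $Cr$ dimensions. Even in characteristic zero this goes beyond \cite{LZ}, since the representation need not be unitary.\\[1ex]
As a substitute for the Hilbert space of \cite{LZ} we use the space of real filtrations of a vector space, a Euclidean building familiar from the study of stability \cite{Ke,HH}. That the lattices in question have fixed points on buildings belongs to non-archimedean superrigidity. The approach to it by harmonic maps combines the regularity theorem of Gromov and Schoen \cite{GS} with Bochner formulas going back to \cite{Ma,Co,MSY,JY}; such formulas also yield property (T) \cite{Pa}. In our situation, the existence of a fixed point is trivial in finite dimension. What is needed is a bound for the distance to a fixed point which does not depend on the building, in particular not on its rank. We obtain it by writing the Bochner formula as a linear inequality for the pull-back metric, in which the target no longer appears, and turning this inequality into a procedure which lowers energy by a fixed factor.\\[1ex]
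The main result is stated in Section \ref{s2}, together with its consequences for generalized Kronecker quivers, for the growth of algebras and for the rank metric. Section \ref{s3} translates it into a fixed point problem. The linear inequality is derived for harmonic functions in Section \ref{s4}, and for harmonic maps to limits of buildings in Section \ref{s5}. Section \ref{s6} contains the uniform fixed point theorem. Section \ref{s7} completes the proof and collects some remarks.

\section{Almost invariant subspaces and uniform expansion}\label{s2}

Throughout, $G$ is a connected non-compact simple real Lie group with finite centre which is not locally isomorphic to ${\rm SO}(n,1)$ or ${\rm SU}(n,1)$; these are the ones with property (T). Thus $G$ has real rank at least two, or is locally isomorphic to ${\rm Sp}(n,1)$, $n\geq 2$, or to $F_{4(-20)}$. We fix a lattice $\Gamma\subset G$. It is finitely generated, and we fix a finite generating set $S$, with word length $|\gamma|$. The main example is $\SL_n(\mathbb{Z})\subset\SL_n(\mathbb{R})$ for $n\geq 3$.\\[1ex]
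For subspaces $U,U'$ of a vector space, we define
$$\partial(U,U')=\dim U/(U\cap U')+\dim U'/(U\cap U').$$
This is a metric, possibly taking the value $\infty$. If $U$ is a finite-dimensional subspace of a representation of $\Gamma$, then $\partial(U,\gamma U)=2\dim (U+\gamma U)/U$. We will prove:

\begin{theorem}\label{main} There exists a constant $C>0$, depending only on $\Gamma$ and $S$, with the following property. Let $F$ be a field, $V$ an $F$-linear representation of $\Gamma$ of arbitrary dimension, and $U\subset V$ a subspace. Then there exists a subrepresentation $W\subset V$ such that
$$\partial(U,W)\leq C\cdot\max_{s\in S}\partial(U,sU).$$
\end{theorem}

The proof will be completed in Section \ref{s7}. We first derive some consequences.\\[1ex]
Let $Q$ be the quiver with two vertices and $|S|+1$ arrows from the first to the second. For a dimension vector ${\bf e}=(e_1,e_2)$, put $\kappa({\bf e})=e_1+e_2$ and $\mu({\bf e})=(e_1-e_2)/\kappa({\bf e})$. Following \cite{R2}, a representation $M$ of $Q$ is a $(\delta,\epsilon)$-expander if $\mu(N)<\mu(M)-\epsilon$ whenever $0\not=N\subset M$ is a subrepresentation with $\kappa(N)\leq\delta\cdot\kappa(M)$. A finite-dimensional representation $V$ of $\Gamma$ defines a representation $M(V)$ of $Q$ of slope zero: we place $V$ at both vertices, and let the arrows act by the identity and by the elements of $S$.

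\begin{corollary}\label{corexp} Let $V$ be a finite-dimensional irreducible representation of $\Gamma$ over any field. Then
$$\dim\Big(U+\sum_{s\in S}sU\Big)\geq\Big(1+\frac{1}{2C}\Big)\cdot\dim U$$
for all subspaces $U$ with $\dim U\leq\frac12\dim V$. Moreover, $M(V)$ is a $(\delta,\frac{1-\delta}{4C+1})$-expander for all $0<\delta<1$.
\end{corollary}

\begin{proof} Let $(U_1,U_2)$ be a non-zero subrepresentation of $M(V)$ of dimension vector ${\bf e}$, so that $U_2$ contains $U_1$ and all $sU_1$. Since $W$ can only be $0$ or $V$, the theorem gives
$$\min(e_1,\dim V-e_1)\leq 2C\cdot(e_2-e_1).$$
This implies the first claim. If $\kappa({\bf e})\leq 2\delta\dim V$, then $e_1\leq\delta\dim V$, and the left hand side is at least $(1-\delta)e_1$. Hence $-\mu({\bf e})\geq(1-\delta)/(4C+1-\delta)$, which proves the second claim.
\end{proof}

{\bf Example:} The group $\SL_3(\mathbb{Z})$ is generated by an elementary matrix and a cyclic permutation matrix. For a prime $\ell\not={\rm char}\,F$, these permute the points of $\mathbb{P}^2(\mathbb{F}_\ell)$. Let $V_\ell$ be the space of $F$-valued functions on this plane with sum zero, modulo the constant ones among them. To see that $V_\ell$ is irreducible, we may assume $F$ algebraically closed. A non-constant function $f$ is non-constant on the complement $A$ of some line. Subtracting its average over the translations of $A$ gives a non-zero function supported on $A$ with sum zero. Such functions form an irreducible representation of the stabilizer of $A$, which permutes the non-trivial characters of the translation group transitively. Thus $f$ generates all functions with sum zero. Consequently, the $M(V_\ell)$ form a uniform expander for the Kronecker quiver with three arrows.

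\begin{corollary} Every infinite-dimensional quotient of the group algebra $F\Gamma$ has exponential growth, of rate at least $1+1/(2C)$ with respect to $S$.
\end{corollary}

\begin{proof} Consider the quotient as a cyclic representation $V$, and let $V_0$ be the sum of its finite-dimensional subrepresentations. Then $V_0\not=V$. If a finite-dimensional subspace $U$ maps onto a subrepresentation of $V/V_0$, then $U+W$ is a subrepresentation for some finite-dimensional subrepresentation $W$, since $S$ is finite; thus $U\subset V_0$. So $V/V_0$ has no non-zero finite-dimensional subrepresentation. By the theorem, the inequality of Corollary \ref{corexp} then holds for all its finite-dimensional subspaces, and the claim follows by iteration.
\end{proof}

Finally, the finite Schreier graphs of $\Gamma$ are expanders with respect to the rank metric on matrices of any size over any field:

\begin{corollary}\label{corrank} If $\Gamma$ acts transitively on a finite set $I$, and $(A_i)_{i\in I}$ are $N\times N$-matrices over a field $F$, then
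$$\frac{1}{|I|}\sum_{i,j\in I}\rk(A_i-A_j)\leq 2C\cdot\max_{s\in S}\sum_{i\in I}\rk(A_i-A_{si}).$$
\end{corollary}

\begin{proof} Let $\Gamma$ permute the summands of $V=\bigoplus_{i\in I}F^{2N}$, and let $U$ be the direct sum of the graphs of the $A_i$. Then $\partial(U,\gamma U)=2\sum_i\rk(A_i-A_{\gamma i})$. For $W$ as in the theorem, we have $\partial(U,\gamma U)\leq 2\partial(U,W)$ for all $\gamma$. It remains to average over the image of $\Gamma$ in the symmetric group of $I$.
\end{proof}

\section{Geometric criterion}\label{s3}

We refer to \cite{BH} for Hadamard spaces, that is, complete ${\rm CAT}(0)$ spaces. Recall that the nearest point projection to a closed convex subset of a Hadamard space is $1$-Lipschitz. Euclidean buildings are understood as in \cite{KL}. They are Hadamard spaces, and finite products and rescalings of Euclidean buildings are again Euclidean buildings.\\[1ex]
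Let $E$ be a finite-dimensional $F$-vector space. A basis $(b_i)$ of $E$, together with real weights $(w_i)$, defines a filtration $x=(x^t)_{t\in\mathbb{R}}$, where $x^t$ is spanned by the $b_i$ with $w_i\geq t$. We denote by $\mathcal{B}(E)$ the set of all such filtrations. Any two filtrations $x,x'$ can be defined using the same basis, with weights $w_i,w_i'$, and we put
$$d(x,x')^2=\sum_i(w_i-w_i')^2.$$
With this metric, $\mathcal{B}(E)$ is the product of a line and the Euclidean cone over the spherical building of $E$. It is thus a Euclidean building, which is locally finite if $F$ is finite. The filtrations with all weights in $[0,1]$ form a closed convex subset.\\[1ex]
We will need limits of buildings of growing rank:

\begin{definition}\label{deflike} A Hadamard space $Y$ is called building-like if, for every finite subset $P\subset Y$ and every $\epsilon>0$, there exists a closed convex subset $Z\subset Y$ which is isometric to a closed convex subset of a Euclidean building, and whose $\epsilon$-neighbourhood contains $P$.
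\end{definition}

The same property then holds for all compact subsets $P$.\\[1ex]
Now let $V$ be a representation of $\Gamma$, and let $U$ be a subspace such that $r=\max_{s\in S}\partial(U,sU)$ is finite. Then $\partial(U,\gamma U)\leq r|\gamma|$, and thus
$$U_k^-=\bigcap_{|\gamma|\leq k}\gamma U\quad\mbox{ has finite codimension in }\quad U_k^+=\sum_{|\gamma|\leq k}\gamma U.$$
Let $Y_k\subset\mathcal{B}(U_k^+/U_k^-)$ be the set of filtrations with weights in $[0,1]$. We view its points as families $(x^t)_{0<t\leq 1}$ of subspaces of $V$ lying between $U_k^-$ and $U_k^+$. The resulting inclusion $Y_k\subset Y_{k+1}$ is isometric, since it only adds basis vectors which have weight $0$, or weight $1$, for all points of $Y_k$. We define $Y(U)$ as the completion of $\bigcup_kY_k$. This is a building-like Hadamard space on which $\Gamma$ acts by isometries. The constant family $x^t=U$ defines a point $x_U\in Y(U)$, and we have
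\begin{equation}\label{disp} d(x_U,\gamma x_U)^2=\partial(U,\gamma U)\leq r|\gamma|.\end{equation}

\begin{lemma}\label{rounding} If $\Gamma$ fixes a point $y\in Y(U)$ with $d(y,x_U)^2\leq M$, where $M>0$, then there exists a subrepresentation $W\subset V$ with $\partial(U,W)\leq 18M$.
\end{lemma}

\begin{proof} Put $\epsilon=1/(6(18M+1))$. Choose $x\in\bigcup_kY_k$ so close to $y$ that $d(x,x_U)^2\leq 2M$ and $d(x,\gamma x)<\epsilon$ for all $\gamma\in\Gamma$. All weights of $x_U$ are $0$ or $1$, thus at most $18M$ weights of $x$ lie in $[\frac13,\frac23]$. Hence some $t$ in this interval has distance at least $\epsilon$ from all weights of $x$. Using a common basis for $x$ and $\gamma x$, we find $x^t=(\gamma x)^t=\gamma(x^t)$. So $W=x^t$ is a subrepresentation. In a common basis for $x$ and $x_U$, every vector belonging to exactly one of $U$ and $W$ contributes at least $\frac19$ to $d(x,x_U)^2$. This proves the bound.
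\end{proof}

\section{A differential inequality on the symmetric space}\label{s4}

Let $K\subset G$ be a maximal compact subgroup, with Cartan decomposition $\mathfrak{g}=\fk\oplus\fp$. We equip $X=G/K$, with base point $o$, with the metric $g$ induced by the Killing form. Its Ricci tensor is then $-\frac12g$, and every $G$-invariant tensor field on $X$ is parallel. The result of this section is a version of the Bochner formulas of \cite{Ma,Co,MSY,JY}. We include a proof, since we need a pointwise statement of a particular shape.\\[1ex]
We view $\fk$ as a subalgebra of $\mathfrak{so}(\fp)$, and equip the latter with the scalar product $\langle A,B\rangle=-\frac12\tr(AB)$. Let $\theta$ be the maximal operator norm of a unit vector of $\fk$. The following lemma is where we need our assumption on $G$.

\begin{lemma}\label{theta} We have $\theta<1$.
\end{lemma}

\begin{proof} If the non-zero eigenvalues of $A\in\mathfrak{so}(\fp)$ are $\pm\sqrt{-1}\,a_j$, then $\langle A,A\rangle=\sum_ja_j^2$, while the operator norm is $\max_j|a_j|$. We thus have to show that no $A\in\fk$ has rank two.\\[1ex]
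For ${\rm Sp}(n,1)$, the rotation angles of an element of a maximal torus of $\fk$ are the $2n$ numbers $c_j\pm c_0$ for $1\leq j\leq n$. For $F_{4(-20)}$, they are the eight numbers $\frac12(c_1\pm c_2\pm c_3\pm c_4)$. In both cases (using $n\geq 2$), each angle is a linear combination of the others, so that it cannot be the only non-zero one.\\[1ex]
Now let $G$ have real rank at least two. Assume that $A\in\fk$ satisfies $A\xi=\eta$, $A\eta=-\xi$ for orthonormal $\xi,\eta\in\fp$, and vanishes on their orthogonal complement. Choose a maximal abelian subspace $\fa\subset\fp$ containing $\xi$. By invariance of the Killing form, $\eta=[A,\xi]$ is orthogonal to $\fa$. The one-parameter group of $A$ contains an element $k$ acting by $-1$ on $\xi,\eta$ and trivially on their complement. It preserves $\fa$ and induces the reflection $\sigma$ along $\xi$.

We have an orthogonal decomposition $\fp=\fa\oplus\bigoplus_{\pm\beta}\fp_\beta$ indexed by the restricted roots up to sign, where $({\rm ad}\,\zeta)^2$ acts on $\fp_\beta$ by $\beta(\zeta)^2$ for $\zeta\in\fa$. The restricted root system is irreducible, so some root $\beta$ is neither proportional nor orthogonal to $\xi$. Then $k\fp_\beta=\fp_{\sigma\beta}$ is orthogonal to $\fp_\beta$. For $0\not=v\in\fp_\beta$, the vector $v-kv$ is thus a non-zero multiple of $\eta$, so that $\eta$ has a non-zero component in $\fp_\beta$. On the other hand, every $\zeta\in\fa\cap\xi^\perp$ commutes with $A$ and $\xi$, thus with $\eta$. Hence $\beta$ vanishes on $\fa\cap\xi^\perp$, a contradiction.
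\end{proof}

Let $(A_a)$ be an orthonormal basis of $\fk$, and let $(B_b)$ be an orthonormal basis of its orthogonal complement in $\mathfrak{so}(\fp)$.

\begin{lemma}\label{positive} For every symmetric endomorphism $H$ of $\fp$ of trace zero, we have
$$\sum_b\tr(B_bHB_bH)\geq(1-\theta^2)\cdot\tr(H^2).$$
\end{lemma}

\begin{proof} Using the basis $(E_{ij}-E_{ji})_{i<j}$ of $\mathfrak{so}(\fp)$, we find
$$\sum_aA_aHA_a+\sum_bB_bHB_b=H-\tr(H)\cdot{\rm id}=H.$$
Under ${\rm End}(\fp)\simeq\fp\otimes\fp$, the map $H\mapsto\sum_aA_aHA_a$ becomes the self-adjoint operator $-\sum_aA_a\otimes A_a$. It suffices to bound its eigenvalues from above by $\theta^2$.

The Casimir element $-\sum_aA_a^2$ acts on the irreducible $\fk$-module $L_\nu$ of highest weight $\nu$ by $c(\nu)=\langle\nu,\nu+2\rho\rangle$, where $\rho$ is half the sum of the positive roots of $\fk$. Let $L_\lambda,L_{\lambda'}$ be summands of $\fp\otimes\mathbb{C}$. On a summand $L_\nu$ of $L_\lambda\otimes L_{\lambda'}$, our operator acts by
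$$\tfrac12(c(\nu)-c(\lambda)-c(\lambda'))\leq\tfrac12(c(\lambda+\lambda')-c(\lambda)-c(\lambda'))=\langle\lambda,\lambda'\rangle,$$
since $\lambda+\lambda'-\nu$ is a sum of positive roots and $\nu$ is dominant. By the definition of $\theta$, all weights of $\fp\otimes\mathbb{C}$ have norm at most $\theta$, which finishes the proof.
\end{proof}

The tensor $T^{ikjl}=\sum_b(B_b)_{ik}(B_b)_{jl}$ is $K$-invariant, and thus extends to a parallel tensor field on $X$. For a field $\pi$ of symmetric bilinear forms, we define (summing over repeated indices)
$$\mathcal{L}\pi=\frac{1}{1-\theta^2}\nabla_i\nabla_j(T^{ikjl}\pi_{kl})-\frac12\Delta\tr\pi.$$
Thus $\mathcal{L}\pi=\nabla_i\nabla_j(P^{ijkl}\pi_{kl})$ for a parallel tensor field $P$. The formal adjoint $\mathcal{L}^*$ is given on functions by $\langle\pi,\mathcal{L}^*\varphi\rangle=P^{ijkl}\pi_{kl}\nabla_i\nabla_j\varphi$.

\begin{proposition}\label{bochner} Every harmonic function $f$ on an open subset of $X$ satisfies
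$$\mathcal{L}(df\otimes df)\geq\tfrac12|df|^2.$$
\end{proposition}

\begin{proof} Write $f_k=\nabla_kf$, and let $H$ be the Hessian of $f$, which is symmetric of trace zero. Since $T$ is skew-symmetric in $j,l$, we have $\nabla_j(T^{ikjl}f_kf_l)=T^{ikjl}H_{kj}f_l$, and thus
$$\nabla_i\nabla_j(T^{ikjl}f_kf_l)=T^{ikjl}(\nabla_i\nabla_kf_j)f_l+\sum_b\tr(B_bHB_bH).$$
Since $T$ is also skew-symmetric in $i,k$, the first summand only involves the contractions $(B_b)_{ik}R_{ikjm}$ with the curvature tensor. These vanish: for fixed $j,m$, the matrix $(R_{ikjm})_{i,k}=(R_{jmik})_{i,k}$ belongs to $\fk$, because $R(\xi,\eta)=-{\rm ad}[\xi,\eta]$. By Lemma \ref{positive}, the second summand is at least $(1-\theta^2)|H|^2$. Combining this with the classical Bochner formula
\begin{equation}\label{classical}\tfrac12\Delta|df|^2=|H|^2-\tfrac12|df|^2\end{equation}
proves the claim.
\end{proof}

\section{Harmonic maps to building-like spaces}\label{s5}

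We recall some results of \cite[Chapters 1 and 2]{KS}. Let $\Omega\subset X$ be an open ball, and let $Y$ be a Hadamard space. For an $L^2$-map $u:\Omega\rightarrow Y$, let $e_\epsilon(u)(x)$ be the suitably normalized average of $d(u(x),u(x'))^2/\epsilon^2$ over the points $x'$ at distance $\epsilon$ from $x$. The map $u$ has finite energy if $\limsup_{\epsilon\rightarrow 0}\int\varphi\,e_\epsilon(u)$ is bounded for $\varphi\in C_c(\Omega)$ with $0\leq\varphi\leq 1$. Such maps have the following properties.
\begin{enumerate}
\item[(a)] There is an integrable field $\pi_u$ of positive semi-definite symmetric forms, the pull-back metric, such that $\int\varphi\,e_\epsilon(u)\rightarrow\int\varphi\tr\pi_u$. For small $\epsilon$, these integrals are bounded by a constant, depending on $\varphi$, times the energy $E(u)=\int_\Omega\tr\pi_u$. The energy is lower semicontinuous under $L^2$-convergence.
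\item[(b)] For a smooth vector field $\xi$, the function $|u_*\xi|=\pi_u(\xi,\xi)^{1/2}$ is the limit of the metric difference quotients of $u$ along the flow of $\xi$. In particular, composing $u$ with a $1$-Lipschitz map does not increase $\pi_u$.
\item[(c)] Maps of finite energy have boundary values, and can be glued along common boundary values. Among the maps with the boundary values of $u$, there is a unique one of minimal energy. Such minimizers are called harmonic. They are locally Lipschitz in $\Omega$.
\item[(d)] If $h,h'$ are harmonic, then $d(h,h')^2$ is weakly subharmonic.
\end{enumerate}

From now on, $c_1,c_2,\ldots$ denote positive constants which depend neither on the target space nor on the maps and actions under consideration.

\begin{lemma}\label{close} If $h$ is the harmonic map with the boundary values of $u$, then
$$\|\pi_u-\pi_h\|^2_{L^1(\Omega)}\leq c_1\cdot E(u)\cdot(E(u)-E(h)).$$
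\end{lemma}

\begin{proof} Let $w(x)$ be the midpoint of $u(x)$ and $h(x)$, and let $(\xi_i)$ be an orthonormal frame on $X$. By convexity of the metric and (b), we have $|w_*\xi_i|\leq\frac12(|u_*\xi_i|+|h_*\xi_i|)$. Since $w$ has the same boundary values as $h$, we find
$$E(h)\leq E(w)\leq\frac12(E(u)+E(h))-\frac14\sum_i\int_\Omega(|u_*\xi_i|-|h_*\xi_i|)^2.$$
By the Cauchy-Schwarz inequality and $E(h)\leq E(u)$, this yields
$$\Big(\int_\Omega|(\pi_u-\pi_h)(\xi_i,\xi_i)|\Big)^2\leq 8E(u)\cdot(E(u)-E(h)).$$
Applying this also to frames containing $(\xi_i+\xi_j)/\sqrt2$ bounds the remaining entries of $\pi_u-\pi_h$.
\end{proof}

The following regularity theorem is \cite[Theorem 6.4]{GS} for locally finite buildings, and is extended to all Euclidean buildings in \cite{BDM}. As we explain in Section \ref{s7}, the first case suffices for all our results on finite-dimensional representations.

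\begin{theorem}\label{regularity} Let $h$ be a harmonic map from $\Omega$ to a Euclidean building. There exists a closed subset $\Sigma\subset\Omega$ of Hausdorff codimension at least two such that every point of $\Omega\setminus\Sigma$ has a neighbourhood which $h$ maps into a flat. For every compact $\Omega_1\subset\Omega$, there exist Lipschitz functions $\psi_k:\Omega\rightarrow[0,1]$ which vanish near $\Sigma\cap\Omega_1$, converge pointwise to $1$ outside $\Sigma$, and satisfy
$$\lim_{k\rightarrow\infty}\int_{\Omega_1}|\nabla^2h|\cdot|\nabla\psi_k|=0.$$
\end{theorem}

We use this theorem only qualitatively, for one building at a time. The resulting inequality contains no trace of the building:

\begin{proposition}\label{weak} Let $h:\Omega\rightarrow Y$ be a harmonic map to a building-like space. For every smooth function $\varphi\geq 0$ with compact support in $\Omega$, we have
$$\frac12\int\varphi\tr\pi_h\leq\int\langle\pi_h,\mathcal{L}^*\varphi\rangle.$$
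\end{proposition}

\begin{proof} First assume that $Y$ is a building. Near a point outside $\Sigma$, the map $h$ is a tuple of harmonic functions $f$, and $\pi_h$ is the sum of the $df\otimes df$. By Proposition \ref{bochner}, we thus have ${\rm div}\,J\geq\frac12\tr\pi_h$ outside $\Sigma$, where $J^i=\nabla_j(P^{ijkl}(\pi_h)_{kl})$. Since $h$ is locally Lipschitz, $|\nabla\pi_h|$ and $|J|$ are bounded by a multiple of $|\nabla^2h|$ on every compact subset of $\Omega$.\\[1ex]
Choose $\psi_k$ as in Theorem \ref{regularity} for the support of $\varphi$. Multiplying (\ref{classical}) by $\varphi^2\psi_k$ and integrating by parts gives
$$\int\varphi^2\psi_k|\nabla^2h|^2\leq\frac12\int\varphi^2|\nabla h|^2+\int\big(2\varphi\psi_k|\nabla\varphi|+\varphi^2|\nabla\psi_k|\big)\,|\nabla h|\,|\nabla^2h|.$$
The term involving $\nabla\psi_k$ tends to zero. The term involving $\nabla\varphi$ is at most half of the left hand side plus $2\int|\nabla\varphi|^2|\nabla h|^2$. By Fatou's lemma, and since $\varphi$ is arbitrary, $|\nabla^2h|$ is locally square integrable in $\Omega$. So $\pi_h$ is locally bounded, and has a locally integrable gradient outside the closed set $\Sigma$. As $\Sigma$ has vanishing Hausdorff measure in codimension one, it follows that $\pi_h\in W^{1,1}_{\rm loc}(\Omega)$. We can now pass to the limit in
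$$\frac12\int\varphi\psi_k\tr\pi_h\leq-\int\psi_k\langle\nabla\varphi,J\rangle-\int\varphi\langle\nabla\psi_k,J\rangle.$$
The last integral tends to zero, and a further integration by parts gives $-\int\langle\nabla\varphi,J\rangle=\int\langle\pi_h,\mathcal{L}^*\varphi\rangle$. This proves the claim for buildings.\\[1ex]
Now let $Y$ be building-like. After shrinking $\Omega$, we can assume that $h$ is Lipschitz on its closure. Choose $Z_k\subset Y$ as in Definition \ref{deflike} whose $\frac1k$-neighbourhood contains the image of $h$. Let $v_k$ be the composition of $h$ with the projection to $Z_k$, and let $h_k:\Omega\rightarrow Z_k$ be the harmonic map with the boundary values of $v_k$. Projections do not increase energy, thus $h_k$ is also harmonic as a map to $Y$, and as a map to the building containing $Z_k$. In particular, the claim holds for $h_k$.

By (d) and the maximum principle, we have $d(h_k,h)\leq\frac1k$. Since $E(h_k)\leq E(v_k)\leq E(h)$, lower semicontinuity shows that $E(h_k)$ and $E(v_k)$ both converge to $E(h)$. Together with $\pi_{v_k}\leq\pi_h$, this implies $\pi_{v_k}\rightarrow\pi_h$ in $L^1$. By Lemma \ref{close}, we also have $\pi_{h_k}-\pi_{v_k}\rightarrow 0$ in $L^1$. The inequality thus passes to the limit, finishing the proof.
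\end{proof}

\section{Construction of fixed points}\label{s6}

In this section, $G$ acts continuously by isometries on a building-like space $Y$. Our aim is the following uniform fixed point theorem.

\begin{theorem}\label{fixed} There exists a constant $c_2$, independent of $Y$ and of the action, such that for every $y\in Y$ there is a $G$-fixed point $y'$ with
$$d(y,y')\leq c_2\cdot\sup\{d(y,gy)\,|\,g\in G,\ d(o,go)\leq 2\}.$$
\end{theorem}

We will use barycentres of probability measures on $Y$ with separable support and finite first moment. They commute with isometries. By \cite[Theorem 6.3]{St}, the distance between the barycentres of the laws of two $Y$-valued random variables is at most the expected distance between the variables.\\[1ex]
We call a map $u:X\rightarrow Y$ admissible if it is $G$-equivariant and has finite energy on every ball. Such a map is continuous. Moreover, $\pi_u$ agrees almost everywhere with a $G$-invariant, thus parallel, tensor field, and $e(u)=\tr\pi_u$ is a constant. Applying (b) to the functions $d(z,u(\cdot))$ for $z\in Y$, we find
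\begin{equation}\label{lip} d(u(x),u(x'))\leq\sqrt{e(u)}\cdot d(x,x').\end{equation}

The next lemma is the central step.

\begin{lemma}\label{contraction} There exist constants $c_3<1$ and $c_4$ such that, for every admissible map $u$, there is an admissible map $u'$ with
$$e(u')\leq c_3\cdot e(u)\quad\mbox{ and }\quad d(u(o),u'(o))^2\leq c_4\cdot e(u).$$
\end{lemma}

\begin{proof} The orbit $\Gamma o$ is discrete in $X$. We fix a ball $\Omega$ around $o$, so small that the closed balls of the same radius around distinct points of $\Gamma o$ are disjoint. Let $h:\Omega\rightarrow Y$ be the harmonic map with the boundary values of $u$. By uniqueness, it is $K$-equivariant. We write $E(u)={\rm vol}(\Omega)\cdot e(u)$ for the energy of $u$ on $\Omega$.\\[1ex]
We first show that $h$ has definitely less energy than $u$. Fix a smooth function $\varphi\geq 0$ with compact support in $\Omega$ and $\int\varphi=1$. Since $\pi_u$ is parallel, we have $\int\langle\pi_u,\mathcal{L}^*\varphi\rangle=0$. Proposition \ref{weak} thus yields
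$$\frac12e(u)\leq\frac12\int\varphi\tr(\pi_u-\pi_h)+\int\langle\pi_h-\pi_u,\mathcal{L}^*\varphi\rangle\leq c_5\cdot\|\pi_u-\pi_h\|_{L^1(\Omega)}.$$
By Lemma \ref{close}, it follows that
\begin{equation}\label{gain} E(u)-E(h)\geq c_6\cdot e(u).\end{equation}
The function $d(u,h)$ vanishes on the boundary of $\Omega$, and its gradient has length at most $(\tr\pi_u)^{1/2}+(\tr\pi_h)^{1/2}$. The Poincar\'e inequality therefore gives
\begin{equation}\label{move}\int_\Omega d(u,h)^2\leq c_7\cdot e(u).\end{equation}

Next we make this replacement on a random family of disjoint balls. Let $\omega=g_0\Gamma$ be distributed according to the invariant probability measure on $G/\Gamma$. We define $u_\omega:X\rightarrow Y$ by
$$u_\omega(x)=g\,h(g^{-1}x)\quad\mbox{ if $x\in g\Omega$ for some $g\in g_0\Gamma$},$$
and by $u_\omega(x)=u(x)$ for all other $x$. This is well defined since $h$ is $K$-equivariant. It is measurable in $(\omega,x)$ with separable range, and satisfies $u_{g\omega}(gx)=g\,u_\omega(x)$ for all $g\in G$. By (c), the map $u_\omega$ has finite energy on every ball, bounded independently of $\omega$.

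The expected counting measure of the random set $g_0\Gamma o$ is $G$-invariant, so it equals $a\cdot{\rm vol}$ for a constant $a>0$. Since $G$ is unimodular, we obtain the following formula. If $f$ is a $K$-invariant integrable function on $\Omega$, and $f_\omega$ is defined by $f(g^{-1}x)$ on the balls $g\Omega$, $g\in g_0\Gamma$, and by zero elsewhere, then
\begin{equation}\label{average}\int_{G/\Gamma}f_\omega(x)\,d\omega=a\int_\Omega f\quad\mbox{ for all }x\in X.\end{equation}

We define $u'(x)$ as the barycentre of the law of $u_\omega(x)$. By (\ref{move}), and (\ref{average}) for $f=d(u,h)^2$, it exists and satisfies
$$d(u(x),u'(x))^2\leq\int d(u(x),u_\omega(x))^2\,d\omega\leq ac_7\cdot e(u).$$
The map $u'$ is $G$-equivariant. Moreover, we have
$$d(u'(x),u'(x'))^2\leq\int d(u_\omega(x),u_\omega(x'))^2\,d\omega,$$
and thus $e_\epsilon(u')\leq\int e_\epsilon(u_\omega)\,d\omega$. By (a) and dominated convergence, $u'$ has finite energy on every ball, and $\tr\pi_{u'}\leq\int\tr\pi_{u_\omega}\,d\omega$ almost everywhere. So $u'$ is admissible. Using (\ref{average}) for $f=e(u)-\tr\pi_h$, and then (\ref{gain}), we conclude that
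$$e(u')\leq e(u)-a\cdot(E(u)-E(h))\leq(1-ac_6)\cdot e(u),$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}] Denote the supremum in the theorem by $D$. Fix a Lipschitz function $\chi\geq 0$ on $[0,\infty[$, supported in $[0,1]$, such that $\chi(d(o,go))\,dg$ is a probability measure on $G$. For $x\in X$, let $u_0(x)$ be the barycentre of the image of $\chi(d(x,go))\,dg$ under $g\mapsto gy$. Then $u_0$ is $G$-equivariant, and $d(u_0(o),y)\leq D$.

If $d(o,x)\leq 1$, the measures defining $u_0(o)$ and $u_0(x)$ are supported in the ball of radius $D$ around $y$, and differ in total variation by at most $c_8\cdot d(o,x)$. Thus $d(u_0(o),u_0(x))\leq 2c_8D\cdot d(o,x)$. By equivariance, $u_0$ is $2c_8D$-Lipschitz. It is therefore admissible, with $e(u_0)\leq c_9D^2$.

Iterating Lemma \ref{contraction}, we find admissible maps $u_k$ with
$$e(u_k)\leq c_3^kc_9D^2,\qquad d(u_k(o),u_{k+1}(o))^2\leq c_4c_3^kc_9D^2.$$
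So the points $u_k(o)$ converge to a point $y'$ whose distance to $y$ is bounded by a constant multiple of $D$. By (\ref{lip}), we have $d(u_k(o),gu_k(o))\rightarrow 0$ for every $g\in G$. Hence $y'$ is fixed by $G$.
\end{proof}

\section{Proof of the main result and concluding remarks}\label{s7}

To pass from $G$ to $\Gamma$, we induce actions on Hadamard spaces as in \cite{Mo}. Let $\mathcal{D}\subset G$ be a Borel fundamental domain for $G/\Gamma$, and normalize the Haar measure so that $\mathcal{D}$ has measure one. For $g\in G$ and $z\in\mathcal{D}$, define $\alpha(g,z)\in\Gamma$ by $gz\in\mathcal{D}\alpha(g,z)$. We can choose $\mathcal{D}$ such that
$$N(g)=\int_{\mathcal{D}}|\alpha(g,z)|\,dz<\infty\quad\mbox{ for all }g\in G.$$
This is clear if $\Gamma$ is cocompact. In general, Shalom proved that $|\alpha(g,\cdot)|$ can even be made square integrable; see \cite{Sh1}, based on \cite{LMR}, for higher rank, and \cite{Sh2} for rank one. The function $N$ is measurable, symmetric and subadditive. Since $A^{-1}A$ is a neighbourhood of the identity for every $A\subset G$ of positive measure, $N$ is bounded on compact sets.

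\begin{proof}[Proof of Theorem \ref{main}] We can assume that $r=\max_{s\in S}\partial(U,sU)$ is finite and non-zero. Let $Y$ be the space of measurable maps $f:G\rightarrow Y(U)$ with separable range, up to equality almost everywhere, such that
$$f(z\gamma)=\gamma^{-1}f(z)\mbox{ for all }\gamma\in\Gamma\quad\mbox{ and }\quad\int_{\mathcal{D}}d(f(z),x_U)^2\,dz<\infty.$$
Restriction to $\mathcal{D}$ identifies $Y$ with the Hadamard space $L^2(\mathcal{D},Y(U))$. Finitely many of its elements can be approximated by maps which are constant on the parts of a common finite partition of $\mathcal{D}$, with values in a common $Y_k$. These maps form a closed convex subset, isometric to a finite product of rescaled copies of $Y_k$. Thus $Y$ is building-like.\\[1ex]
Let $f_0\in Y$ be the map with constant value $x_U$ on $\mathcal{D}$, and put $(gf)(z)=f(g^{-1}z)$. By (\ref{disp}), we have
\begin{equation}\label{induced} d(f_0,g^{-1}f_0)^2=\int_{\mathcal{D}}\partial(U,\alpha(g,z)U)\,dz\leq r\cdot N(g).\end{equation}
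In particular, $G$ preserves $Y$, and it acts by isometries since the measure on $G/\Gamma$ is invariant. The action is continuous. Indeed, the orbit map of any $f$ is measurable with separable image, so for every $\epsilon>0$ it maps some set $A$ of positive measure into a ball of radius $\epsilon$. Then $d(f,gf)\leq 2\epsilon$ for all $g\in A^{-1}A$.\\[1ex]
By Theorem \ref{fixed} and (\ref{induced}), there exists a $G$-fixed point $f\in Y$ with $d(f,f_0)^2\leq c_{10}r$, where $c_{10}$ depends only on $\Gamma\subset G$ and $S$. The map $f$ is almost everywhere equal to a constant $y\in Y(U)$. This point is fixed by $\Gamma$, and $d(y,x_U)^2\leq c_{10}r$. Lemma \ref{rounding} now proves the theorem with $C=18c_{10}$.
\end{proof}

{\bf Remarks:}
\begin{itemize}
\item The extension \cite{BDM} of the Gromov-Schoen theorem is needed only if both $F$ and $\dim V$ are infinite. Namely, if $F$ is finite, all buildings in the proof are locally finite. Now let $F$ be arbitrary and $V$ finite-dimensional. In a basis adapted to $U$, the representation is defined over a finitely generated subring of $F$, and $\partial(U,\gamma U)$ is twice the rank of a block of the matrix of $\gamma$. Given $\gamma$, we invert a non-zero minor of maximal size of this block, and reduce modulo a maximal ideal. This gives a representation over a finite field, preserves the rank for $\gamma$, and does not increase the ranks for the $s\in S$. Thus $\partial(U,\gamma U)\leq 2Cr$ for all $\gamma$. Lemma \ref{rounding}, applied to the circumcentre of $\Gamma x_U$, gives $\partial(U,W)\leq 36Cr$.
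\item If $\partial(U,\gamma U)$ is assumed to be bounded on the whole group, an invariant subspace at finite distance from $U$ exists for any group \cite{Wa}. The content of Theorem \ref{main} is that it suffices to test the generators.
\item Property (T) alone does not imply our results; compare \cite[Section 4]{LZ}. The Kazhdan group $\SL_3(\mathbb{F}_p[t])$ acts irreducibly on the $\mathbb{F}_p$-vector space $(\mathbb{F}_p[t]/(P))^3$ for every irreducible polynomial $P$. Each of its elements moves the subspace of triples of degree less than $\frac12\deg P$ by an amount which is bounded independently of $P$. So Theorem \ref{main} fails for lattices over local fields of positive characteristic. We do not know whether it holds for lattices in $\SL_3(\mathbb{Q}_p)$.
\item We have not estimated the constant $C$. It would be interesting to compare the expansion of the representations $M(V)$ with the optimal coefficients determined in \cite{R1}, which random representations over finite fields approach \cite{JR}.
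\end{itemize}

\end{document}
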